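\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fL}{\mathfrak L}
\newcommand{\one}{\mathbf 1}
\newcommand{\hh}{\tilde h}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\beta_{\mathrm{eff}}}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Arm}{Arm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Current loops of the two dimensional XY model\\ in the BKT phase}
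\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the loops of the random current expansion of the two
dimensional XY model have a conformally invariant scaling limit at every
temperature of the Berezinskii--Kosterlitz--Thouless phase. The limit is an
explicit family of level loops of a Gaussian free field. At the transition
point it is the nested conformal loop ensemble $\CLE_4$, and there every
non-crossing decomposition of the net current, in the XY or the Villain model,
has this same limit. The proofs start from the Gaussian limit of the dual
heights in a square with free boundary, which we quote from recent work.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

Let $D\subset\C$ be a bounded Jordan domain. Let $D_\delta$ be the inside of a
simple closed path of $\delta\Z^2$ that converges to $\partial D$ as a curve
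when $\delta\to0$. Put an angle $\theta_u$ on every face $u$ of $D_\delta$.
The XY and Villain models with free boundary condition at inverse temperature
$\beta$ have densities proportional to
\[
 \prod_{u\sim v}e^{\beta\cos(\theta_u-\theta_v)}
 \qquad\text{and}\qquad
 \prod_{u\sim v}\sum_{m\in2\pi\Z}e^{-\frac\beta2(\theta_u-\theta_v-m)^2}.
\]
Both models have a Berezinskii--Kosterlitz--Thouless (BKT) transition at some
$\beta_c\in(0,\infty)$, beyond which correlations decay like a power
\cite{FS,vEL,AHPS}. Park and Wu \cite{PW} recently found the exact asymptotics
of the Villain two-point function at low temperature. The exponent is
$1/(2\pi\be)$ for an effective stiffness $\be$, and the leading term is scale
and rotation invariant. The preprints \cite{OA1,OA2} identify Gaussian limits
of the dual height fields for all $\beta\ge\beta_c$, and the universal value
$\be(\beta_c)=2/\pi$ predicted in \cite{NK}.

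These results concern correlations and averages of fields. The BKT phase is
expected to be conformally invariant in a stronger, geometric sense. In
particular, the loops of the high temperature expansion at $\beta_c$ should
behave like those of the critical loop $O(2)$ model \cite{Nie}, whose predicted
limit is $\CLE_4$. We prove this, and we find the limit of the loops in the
whole phase.

Expand each factor of the XY weight in powers of
$e^{\pm i(\theta_u-\theta_v)}$ and integrate out the angles. This gives the
\emph{random current}: integers $n_{uv}\ge0$ on ordered pairs of adjacent
faces, with weight $\prod(\beta/2)^{n_{uv}}/n_{uv}!$, such that inflow equals
outflow at every face. Draw $n_{uv}$ arrows from $u$ to $v$, crossing their
common side at independent uniform points. Going clockwise round a face, read
incoming arrows as opening brackets and outgoing arrows as closing brackets,
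and join each arrow to its partner. This \emph{left-turn rule} splits the
current into a collection $\fL_\delta$ of oriented, non-crossing loops.

The current is the gradient of an integer-valued function $\hh$ on the union
of the edges of $\delta\Z^2$. It vanishes outside $D_\delta$ and is larger by
one on the left of each arrow. We write $h$ for its restriction to the
vertices.

Let $\Phi$ be the Gaussian free field (GFF) in $D$ with zero boundary values
and covariance $\be(-\Delta)^{-1}$. Aru, Lupu and Sep\'ulveda
\cite{ALS1,ALS3} gave a canonical meaning to the connected components of
$\{\Phi>k\}$ and $\{\Phi<k\}$. We call them the positive and negative
\emph{level-$k$ clusters}; see Section~\ref{sec:inputs}. Let $\fL(\Phi)$
consist of the boundaries of the complementary components of all positive
level-$k$ clusters, $k\in\Z$, oriented with the cluster on the left. Its law is
conformally invariant and depends only on $\be$.

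\begin{theorem}\label{thm:main}
For the XY model and every $\beta\ge\beta_c$, the pair $(h,\fL_\delta)$
converges in law to $(\Phi,\fL(\Phi))$ as $\delta\to0$.
\end{theorem}

At the transition point the pairing rule becomes irrelevant. The \emph{net
current} is $n_{uv}-n_{vu}$ for the XY model. For the Villain model it is the
integer flow of the Fourier expansion, and the corresponding $h$ is the
Discrete Gaussian model. Draw the net current across each edge as parallel unit
arrows. A \emph{non-crossing decomposition} is any way of joining incoming to
outgoing arrows inside the faces without crossings.

\begin{theorem}\label{thm:critical}
Consider the XY or the Villain model at $\beta=\beta_c$, and any non-crossing
decomposition of the net current, which may depend on the configuration. Its
loops converge in law, jointly with $h$, to the nested $\CLE_4$ of $\Phi$.
The limiting orientations are independent and uniform. At $\beta_c$ the
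ensemble $\fL(\Phi)$ of Theorem~\ref{thm:main} is this same nested $\CLE_4$.
\end{theorem}

The mechanism behind Theorem~\ref{thm:critical} is a coincidence of constants.
A level line of $\Phi$ carries the height gap $2\lambda=(\pi\be/2)^{1/2}$ of
Schramm and Sheffield \cite{SS}. This equals the lattice step $1$ exactly when
$\be=2/\pi$.

Theorem~\ref{thm:main} follows from a statement that holds for both models.
For the Villain model, $\hh$ is obtained from $h$ by adding Brownian bridges on
the edges. A \emph{level-$k$ cluster} of $\hh$ is a component of
$\{\hh\ne k\}$. For $k\neq0$, one of them contains $D_\delta^c$.

\begin{theorem}\label{thm:clusters}
Consider either model at $\beta\ge\beta_c$. Jointly with $h$ and for all
$k\in\Z$, the level-$k$ clusters of $\hh$ converge to those of $\Phi$, together
with their signs and their boundary loops. In particular, for every
$\beta\ge\beta_c$ the outer boundaries of the outermost level-$0$ clusters
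converge to $\CLE_4$.
\end{theorem}

For $\beta>\beta_c$ we expect the limit of the current loops to depend on the
pairing rule. We do not identify it for a general rule, nor for the net current.

\subsection{Related works}

For the real-valued lattice GFF, Schramm and Sheffield \cite{SS} proved that
contour lines converge to $\mathrm{SLE}_4$. On the cable graph, Lupu
\cite{Lupu} obtained $\CLE_4$ from sign clusters, and convergence of first
passage sets and of clusters is proved in \cite{ALS2,ALS3}. These proofs use
exact Gaussianity, and the cluster results use the isomorphism with loop
soups. Neither is available for integer heights. We borrow from \cite{ALS2}
the strategy of identifying a limit by a uniqueness theorem for local sets.

Limits described by local sets of the GFF are known for double random currents
\cite{DLQ} and have been announced for Ashkin--Teller currents \cite{OA3}.
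Convergence to $\CLE_4$ was recently proved for the random-cluster model with
$q=4$ \cite{ADHLM}, following the GFF limit of the six-vertex model
\cite{DKLM}. The XY model is not known to be integrable. To our knowledge no
conformally invariant limit of its loops was known at any temperature.

The correlation inequalities that we use come from \cite{RSD,AHPS,LO,Lam}.
Cable extensions of the dual heights, and loop representations of the XY
model, are central in \cite{vEL,AHPS,Lam}.

\subsection{Overview of the method}

Revealing a cluster of $\hh$ leaves a copy of the same model, with constant
boundary values, in a random and very rough domain. Part I proves that the
field converges to the GFF in every such domain. We first show that a cluster
is unlikely to come close to a given point. Reflection positivity then shows
that the Laplacian of the field is asymptotically independent of any
half-plane. An analytic continuation, in the manner of the Reeh--Schlieder
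theorem \cite{RS}, extends this independence to a ring surrounding the point.

Part II passes from fields to curves. The main difficulty is that two large
pieces of clusters might touch in the limit without being connected on the
lattice. Crude arm estimates cannot exclude this. We use a first passage
inequality instead: the Dirichlet energy swept out by a cluster is controlled
like a Brownian hitting time, whereas touching would make it infinite. It
follows that clusters are uniformly locally connected. This gives the
convergence of their boundaries as curves, and it supplies the hypotheses of
the continuum uniqueness theorems. At $\beta_c$ an arbitrary level loop is then
squeezed against the boundary of a hole of a first passage set.

\subsection{Relation to the Gaussian limit of the heights}

All three theorems depend on the preprints \cite{OA1,OA2}, and only through
Theorem A below. Those preprints also transfer the Gaussian limit to
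Dirichlet conditions in regular geometries, by a different method. We do not
use that transfer. Part I gives a separate derivation in the generality that
we need. The results on loops and clusters rest on Part II.

\subsection{Basic notations}

$B(x,r)$ is the closed square of centre $x$ and half-side $r$. Squares and
rectangles are rounded to unions of faces. We write
$(h,f)=\delta^2\sum_xh_xf(x)$, and fields converge as random distributions. A
\emph{bump} on $B(x,r)$ is the rescaling to $B(x,r)$ of a fixed smooth radial
probability density supported in the unit disc. Its lattice weights are
normalised to have sum one.

A \emph{hole} of a closed set is a component of its complement in the Riemann
sphere. Its \emph{boundary loop} is the boundary trace of a Riemann map. Closed
sets are compared in the Hausdorff distance. Loops are compared in the uniform
distance up to increasing reparametrisation. Two collections are within $\eps$
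if there is a bijection between subcollections, containing all elements of
diameter larger than $\eps$, that moves each element by at most $\eps$.

Closed sets $K_\delta$ are \emph{uniformly locally connected} (ULC) if for
every $a>0$ there is $\eps>0$ such that, for small $\delta$, any two points of
$K_\delta$ within distance $\eps$ are joined in $K_\delta$ by a path of
diameter at most $a$. The sets $D_\delta^c$ are ULC.

\section{Dual heights on the cable graph}

\subsection{Models}

Let $\cG$ be the union of the edges of $\delta\Z^2$, each edge having length
one. Put
\[
 p_t(n)=e^{-\beta t}I_n(\beta t)\quad(\text{XY},\ n\in\Z),\qquad
 p_t(n)=\frac{e^{-n^2/(2\beta t)}}{\sqrt{2\pi\beta t}}
 \quad(\text{Villain},\ n\in\R).
\]
These are the transition densities of a continuous time simple random walk and
of a Brownian motion.

A \emph{pinned set} $K$ is a locally finite union of closed faces and closed
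subintervals of edges. Suppose that $K^c$ is bounded. The vertices cut
$\cG\setminus K$ into segments $e$, of lengths $\ell_e$. Assign integer heights
to the vertices outside $K$, and prescribed values $b$ to the ends of segments
that lie in $K$. Give this assignment the weight $\prod_ep_{\ell_e}(n_e)$,
where $n_e$ is the increment along $e$, and fill in the segments with
independent bridges. Denote the partition function by $Z^b_K$ and the law of
$\hh$ by $\P_K^b$. We omit $b$ when it is zero. The height function of the
introduction has law $\P_{D_\delta^c}$.

The same construction in a square $Q$ with free boundary gives $\P_{Q,K}$ for
$K\ne\emptyset$. For $K=\emptyset$ it gives an infinite measure $\mu_Q$,
invariant under $\hh\mapsto\hh+1$. We normalise it so that a given vertex has
height zero with mass one, and write $\P_Q$ for the law of the gradient. For a
bump $f$ and an event $E$ depending on the gradient,
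\begin{equation}\label{eq:shift}
 \mu_Q\big(E,\ t\le(h,f)<t+1\big)=\P_Q(E)\qquad(t\in\R).
\end{equation}

From now on \emph{cluster} means level-$0$ cluster unless a level is named. A
cluster \emph{touches} $K$ if its closure meets $K$. The following facts come
from decomposing each bridge at its first and last visit to $k\in\Z$.
\begin{itemize}
\item[(M1)] The reflection $\hh\mapsto2k-\hh$ on a level-$k$ cluster preserves
weights; the boundary values touched by the cluster are reflected with it. In
particular, with zero boundary values the signs of the clusters are independent
and uniform given $|\hh|$, so that
\begin{equation}\label{eq:ES}
 \E\big[(h,f)^2\,\big|\,|\hh|\big]=\sum_C(|h|\one_C,f)^2 .
\end{equation}
\item[(M2)] Reveal $\hh$ on a pinned set and on level-$k$ clusters, chosen one
after the other. The rest of the field has the law $\P^b_A$, where $A$ is the
closure of the revealed set together with $K$, and $b=k$ at the tips of the
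revealed clusters.
\item[(M3)] The intensity with which a given set $C$, not touching $K$, occurs
as a level-$k$ cluster with given values of $\hh-k$ is
$w\,Z_{K\cup\bar C}^{b,k}/Z^b_K$. Here the boundary value on $\bar C$ is $k$,
and $w$ does not depend on $k$ or $b$.
\end{itemize}
To \emph{explore from $S$} means to reveal $S$ and all clusters meeting it.

\subsection{Correlation inequalities}

\begin{lemma}[cf.\ \cite{LO,Lam}]\label{lem:abs}
For $b\ge0$ the law of $|\hh|$ is positively associated. It increases
stochastically with $b$ and decreases when zero pins are added. For signed $b$
it is dominated by the law with boundary values $|b|$.
\end{lemma}

\begin{proof}
It suffices to check the FKG lattice condition, jointly in $|\hh|$ and $b$, on
fine subdivisions of $\cG$. Adding a zero pin is conditioning on the minimal
value. For the Villain model, the density of $|\hh|$ is a product of one-site
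factors and an Ising partition function with couplings proportional to
$|\hh_x||\hh_y|$. The condition follows from Griffiths' inequalities.

For the XY model, approximate the walk by one with step weights $q(0)=1$ and
$q(\pm1)=\epsilon$ small. Then $a=|\hh|$ has weight
$\prod q(a_x-a_y)\,2^{\kappa(a)}$, where $\kappa$ counts the components of
$\{a>0\}$ without boundary sites. Up to one-site terms, $\kappa$ is a
supermodular function of $\omega(a)=\{xy:a_x,a_y>0\}$. We have
$\omega(a\wedge a')=\omega(a)\cap\omega(a')$. An edge of $\omega(a\vee a')$
outside $\omega(a)\cup\omega(a')$ has values $(1,0)$ and $(0,1)$ in the two
configurations. It loses at most a factor $2$ through $\kappa$ and gains
$\epsilon^{-2}$ through $q$. As $q$ is log-concave, the lattice condition
holds.

By (M1), the law for signed $b$ is that for $|b|$, conditioned on the
decreasing event that no cluster joins boundary values of opposite signs.
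\end{proof}

Each measure above, on a finite subdivision, is obtained by restricting the
weight $\prod_ep_{\ell_e}(n_e)$ to a closed subgroup $\Lambda$ of increment
vectors, or to a coset $\Lambda+b$.

\begin{lemma}[cf.\ \cite{RSD,AHPS,OA2}]\label{lem:group}
Let $Y$ be a linear function of the increments.
\begin{itemize}
\item[(a)] If $\Lambda'\subset\Lambda$, then
$\E_{\Lambda'}e^Y\le\E_\Lambda e^Y$, and so $\Var_{\Lambda'}Y\le\Var_\Lambda Y$.
\item[(b)] $\log\E_{\Lambda+b}e^Y\ge\E_{\Lambda+b}Y+\frac12\Var_\Lambda Y$, and
so $\Var_{\Lambda+b}Y\ge\Var_\Lambda Y$.
\item[(c)] $Z(\Lambda+b)\le Z(\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (c) holds because $p_t$ is positive definite. For a Gaussian weight
$\exp(-\frac12\sum J_en_e^2)$ on a lattice, Regev and Stephens-Davidowitz
\cite{RSD} show the following. The covariance on a coset, also after a linear
tilt, dominates the centred covariance. The centred Laplace transform
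decreases when $J$ increases or the lattice shrinks. This gives (a) and (b) for
the Villain model, real coordinates being limits of fine lattices.

The XY weight is a mixture of such Gaussian weights, with independent $J_e$
\cite{HW}. On $\Lambda$, the law of $J$ has density $Z_J(\Lambda)$ relative to
a product measure. Since $\E_{J,\Lambda}n_e^2$ decreases in $J$, this density
is log-supermodular, so $J$ is positively associated. Comparing the values of
$\E\,n_e^2$ shows that $Z_J(\Lambda')/Z_J(\Lambda)$ increases in $J$ and that
$Z_J(\Lambda+b)/Z_J(\Lambda)$ decreases in $J$. Both $\E_{J,\Lambda}e^Y$ and
$\Var_{J,\Lambda}Y$ decrease in $J$. Association now gives (a). Together with
Jensen's inequality it gives (b).
\end{proof}

By (a), centred Laplace transforms decrease when pins are added or a free
square is enlarged. Comparison with independent increments gives
\begin{equation}\label{eq:dom}
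 \log\E_\Lambda e^{\sum_e v_en_e}\le\beta\sum_e\ell_e(\cosh v_e-1),\qquad
 \Var_\Lambda\sum_e v_en_e\le\beta\sum_e\ell_ev_e^2 .
\end{equation}
For a function $u$ that is linear on segments, with slopes $v_e$, put
$\cE(\hh,u)=\sum v_en_e$ and $\cE(u)=\sum\ell_ev_e^2$. For smooth $g$ put
\[
 X(g)=\sum_{x\sim y}(h_x-h_y)(g(x)-g(y)).
\]
Let $G_K^\delta$ and $G_K$ be the cable and continuum Green operators with zero
values on $K$. Under $\P_K$ we have $(h,f)=\cE(\hh,G^\delta_Kf)$, and therefore
$\Var_K(h,f)\le\beta G_K^\delta(f,f)$. By \eqref{eq:dom}, $X(g)$ has bounded
exponential moments. So does $(h,f)$, if $f$ is bounded and $K^c$ stays in a
fixed bounded set.

\subsection{Quoted results}\label{sec:inputs}

For the XY model, $\beta_c$ is the infimum of the $\beta$ at which the
two-point function does not decay exponentially. For the Villain model it is
the roughening threshold of $h$.

\begin{theoremA}[{\cite{OA2} for XY, \cite{OA1} for Villain}]
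For $\beta\ge\beta_c$ there is $\be>0$ such that, for every square $Q$ and
every $g\in C_c^\infty(\operatorname{int}Q)$,
\begin{equation}\label{eq:gauss}
 \lim_{\delta\to0}\log\E_Q\,e^{X(g)}=\frac{\be}2\int|\nabla g|^2 .
\end{equation}
Moreover $\be(\beta_c)=2/\pi$.
\end{theoremA}

The limit \eqref{eq:gauss} is the theorem on free rectangles in Section~2 of
each reference. There the heights lie in $2\pi\Z$, the coefficient is
$a=4\pi^2\be$, and its critical value is $8\pi$.

A sequence of pinned sets is \emph{admissible} if their complements stay in a
fixed bounded set and the diameters of their components are bounded below. We
use two standard consequences of the Beurling estimate.
\begin{itemize}
\item[(G1)] If a connected subset of $K$ crosses $B(x,r)\setminus B(x,r/2)$ and
$f$ is the bump on $B(x,r)$, then $G^\delta_K(f,f)$ and $G_K(f,f)$ are bounded
by a universal constant.
\item[(G2)] If $K_\delta\to K$ is admissible and $f$ is bounded and continuous,
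then $G^\delta_{K_\delta}f\to G_Kf$ uniformly. Harmonic functions with constant
values on well separated parts of $K_\delta$ converge in the same way.
\end{itemize}
Admissible sequences have convergent subsequences. A limit statement valid for
all of them is therefore uniform over pinned sets with given constants.

Now let $\Phi$ be a GFF with zero boundary values in a bounded simply connected
domain $O$. Every GFF below has covariance $\be$ times the Green function, and
$2\lambda=(\pi\be/2)^{1/2}$. A random closed set $A$ is \emph{local} if there
is a random distribution $\Phi_A$, harmonic off $A$, such that given
$(A,\Phi_A)$ the field $\Phi-\Phi_A$ is a GFF in $O\setminus A$.
\begin{itemize}
\item[(C1)] \cite[Theorem 4.3, Proposition 4.5]{ALS1}. For $a>0$ there is a
unique connected local set $\A_{-a}\supset\partial O$ for which
$\Phi_{\A_{-a}}+a$ is a positive measure carried by $\A_{-a}$. This \emph{first
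passage set} is a function of $\Phi$ and increases with $a$. Applying the
definition to $-\Phi$ gives $\A_a$.
\item[(C2)] \cite{ASW,ALS3}, \cite[Theorem 1.5]{APP}. The field $\Phi$
determines a nested $\CLE_4$ with labelled loops. Each label differs from that
of the parent loop by $\pm2\lambda$, the boundary having label $0$. The signs
are independent and uniform given the loops. Inside a loop, $\Phi$ is the
label plus an independent GFF, which determines the descendants in the same
way. The loops are simple, disjoint from each other and from $\partial O$, and
only finitely many exceed any given diameter. The holes of $\A_{\pm2\lambda}$
in $O$ are the insides of the outermost loops with label $\pm2\lambda$.
\item[(C3)] \cite[Theorems 1 and 2]{ALS3}. There is a unique family of positive
measures $\nu_i$, with supports $C_i$, and signs $s_i$ such that:
\begin{itemize}
\item[(i)] $\Phi=\sum s_i\nu_i$ almost surely in $H^{-1-\eps}$ for all
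$\eps>0$, the sum being ordered by decreasing $\diam C_i$;
\item[(ii)] if $\gamma$ is a smooth simple path from $\partial O$, and
$\gamma^{\rm exc}$ is the closure of the union of the $C_i$ meeting $\gamma$,
then given $\gamma^{\rm exc}$ and the sum over these $i$, which converges in the
same sense, the rest of $\Phi$ is a GFF in $O\setminus\gamma^{\rm exc}$;
\item[(iii)] the $C_i$ are connected, pairwise disjoint and locally finite.
\end{itemize}
This \emph{excursion decomposition} is a function of $\Phi$. It is constructed
by taking the outermost $\CLE_4$ loops, forming in each the first passage set
back to level $0$, and repeating in the holes.
\end{itemize}

The level-$0$ clusters of $\Phi$ in $D$ are the $C_i$, with the signs $s_i$.
For $k\ne0$, the level-$k$ clusters are $\A_k\cup D^c$, with the sign of $-k$,
and the excursion clusters of $\Phi-k$ in the holes of $\A_k$.

\section*{Part I. The free field in rough domains}
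\addcontentsline{toc}{section}{Part I. The free field in rough domains}

\section{The arm estimate}

Fix one of the two models and $\beta\ge\beta_c$. Let $\Arm(x,r,\rho)$ be the
event that some cluster meeting $B(x,r)$ has diameter larger than $\rho$. It is
increasing in $|\hh|$.

\begin{lemma}\label{lem:arm}
Let $Q_\delta$ be squares for which \eqref{eq:gauss} holds for all $g$
supported in $B(x,\rho)$. Then for every bump $f$ and every $M$,
\[
 \lim_{r\to0}\limsup_{\delta\to0}\
 \mu_{Q_\delta}\big(\Arm(x,r,\rho),\ |(h,f)|\le M\big)=0 .
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu_{Q_\delta}$. Let $f_j$ be the bump on $B(x,r_j)$, where
$\rho/4=r_0>r_1>\dots>r_m>2r$. The variance of $(h,f-f_0)$ is bounded by
\eqref{eq:dom}. Hence, by \eqref{eq:shift}, we may assume $f=f_0$.

Order the vertices. On $\Arm$, let $C$ be the cluster realising the event that
has the earliest vertex. Let $s$ be its sign and write $h=s|h|\one_C+h'$. Given
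$C$ and the field on it, $h'$ has the law $\P_{Q,\bar C}$ conditioned on a
decreasing event, namely that no earlier cluster realises $\Arm$. The right side
of \eqref{eq:ES} is increasing for $f\ge0$. Lemma~\ref{lem:abs} and (G1)
therefore give
\[
 \E\big[(h',f_j)^2\,\big|\,C,h|_C\big]\le C_0,\qquad0\le j\le m .
\]

Put $Y=(|h|\one_C,f_0)$. With conditional probability at least $1/2$, the
number $|(h,f_0)|$ is within $(2C_0)^{1/2}$ of $Y$. By \eqref{eq:shift},
$\mu(\Arm,\ i\le Y<i+1)\le C_1$ for every $i$. For an integer $L>M$ and $t>0$,
Chebyshev's inequality gives
\begin{align*}
 \mu\big(\Arm,\ Y\ge L,\ |(h,f_0)|\le M\big)
   &\le\sum_{i\ge L}\frac{C_0C_1}{(i-M)^2},\\
 \mu\big(\Arm,\ Y<L,\ \min_{1\le j\le m}s\,(h,f_j)<-t\big)
   &\le\frac{C_0C_1Lm}{t^2}.
\end{align*}
In the remaining case $s\,(h,f_j-f_0)\ge-t-M$ for all $j$. Its mass is at most
\[
 2(2M+1)\,\P_Q\big((h,f_j-f_0)\ge-t-M\text{ for }1\le j\le m\big).
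\]
Each $f_j-f_0$ is the Laplacian of a smooth function supported in $B(x,\rho)$.
So these $m$ variables are asymptotically Gaussian. Taking
$r_0\gg r_1\gg\dots\gg r_m$ makes their variances as large, and their
correlations as small, as we wish. The last probability is then at most
$2^{1-m}$. Choose $L$, then $m$, then $t$, then the $r_j$, and finally $r$.
\end{proof}

Write $Q_\delta\uparrow\C$ if every compact set eventually lies in $Q_\delta$.
There is no restriction on the speed.

\begin{lemma}\label{lem:plane}
If $Q_\delta\uparrow\C$, then \eqref{eq:gauss} holds under $\P_{Q_\delta}$ for
all $g\in C_c^\infty(\C)$.
\end{lemma}

\begin{proof}
By scaling, let $g$ be supported in $B(0,1)$. Put $v=\be\int|\nabla g|^2$ and
$g_r=g(\cdot/r)$. Take $Q=B(0,2)$ and a bump $f$ supported in
$Q\setminus B(0,1)$. Restrict $\mu_Q$ to $\{0\le(h,f)<1\}$. This is a
probability measure whose gradient has law $\P_Q$.

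Explore from the complement of $B(0,1)$ in $Q$. By Lemma~\ref{lem:arm}, the
explored set misses $B(0,2r)$ with probability $1-o_r(1)$. On this event the
conditional second moment of $X(g_r)$ is at most $\Var_{B(0,1)^c}X(g_r)$, by
(M2) and Lemma~\ref{lem:group}(a). The fourth moment of $X(g_r)$ is bounded
uniformly in $r$ as $\delta\to0$. After rescaling we obtain
\[
 \liminf_{\delta\to0}\Var_{B(0,1/r)^c}X(g)\ge v-o_r(1).
\]
By Lemma~\ref{lem:group}(a), $\liminf\Var_{Q_\delta}X(g)\ge v$, and part (b)
turns this into the lower bound in \eqref{eq:gauss}. The upper bound follows by
comparison with a fixed square.
\end{proof}

\begin{corollary}\label{cor:rsw}
Let $Q_\delta\uparrow\C$. Fix a square $S$, a bounded set $V$ and $\rho>0$. Let
$E$ be the event that all clusters meeting $V$ have diameter at most $\rho$.
\begin{itemize}
\item[(i)] For every $x$,
$\lim_{r\to0}\limsup_\delta\sup_{K\supset S}\P_{Q_\delta,K}(\Arm(x,r,\rho))=0$.
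\item[(ii)] $\liminf_\delta\inf_{K\supset S}\P_{Q_\delta,K}(E)>0$.
\item[(iii)] For some bump $f$ and some $M$,
$\liminf_\delta\mu_{Q_\delta}(E,\ |(h,f)|\le M)>0$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $x_0$ be the centre of $S$, and take $\rho'\le\rho$ much smaller than $S$.
By Lemma~\ref{lem:arm}, \eqref{eq:shift} and \eqref{eq:dom}, we can choose
$r'<\rho'$, and then $M$, so that
\[
 E_0=\Arm(x_0,r',\rho')^c\cap\{|(h,f)|\le M\}
\]
has mass at least $1/2$, where $f$ is the bump on $B(x_0,r')$. Explore from
$B(x_0,r')$. This decides $E_0$, and on $E_0$ the explored set lies in $S$. By
(M2) and Lemma~\ref{lem:abs},
\[
 \tfrac12\,\P_{Q_\delta,S}(\Arm(x,r,\rho))
 \le\mu_{Q_\delta}\big(\Arm(x,r,\rho),\ |(h,f)|\le M\big).
\]
This proves (i), as further pins only decrease the left side. For (ii), cover
$\bar V$ by finitely many squares whose arm probabilities are at most $1/2$, and
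use positive association. For (iii), condition on the exploration deciding
$E_0$ and apply (ii) with $B(x_0,r')$ in place of $S$.
\end{proof}

\section{Dirichlet boundary conditions}

Fix $\delta$ and let $Q\uparrow\C$. The Laplace transforms of the gradient
decrease, so $\P_Q$ and $\mu_Q$ have local limits $\P$ and $\mu$. These do not
depend on the sequence of squares, and so have all the lattice symmetries.

Let $\vartheta$ be the reflection in a horizontal, vertical or diagonal line
through vertices. In a symmetric square the two halves are conditionally
independent and identically distributed given the line. Hence $\P$ and $\mu$
are reflection positive: the form $\mu(\vartheta F'\cdot F)$ is positive
semidefinite on square integrable functions of one half-plane.

Let $\tau$ be the shortest lattice translation normal to the line and pointing
into that half-plane. It is symmetric for this form. It is a contraction, by
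the usual iteration of the Cauchy--Schwarz inequality. The spectral theorem
gives
\begin{equation}\label{eq:spectral}
 \mu(\vartheta F'\cdot\tau^{2n}F)=\int_{[0,1]}t^n\,m(dt),\qquad
 |m|([0,1])\le\|F\|_{L^2(\mu)}\|F'\|_{L^2(\mu)} .
\end{equation}

\begin{proposition}\label{prop:lower}
If $g$ is smooth and supported in $B(0,1/2)$, then
\[
 \liminf_{\delta\to0}\Var_{B(0,1)^c}X(g)\ge v:=\be\int|\nabla g|^2 .
\]
\end{proposition}

\begin{proof}
Fix a small $\eps>0$. Let $S_1=[-1+\eps,1-\eps]\times[1,2]$. Let $S_2,S_3,S_4$
be its rotations about the origin that lie to the right, to the left and below.
Let $f_i$ be a bump supported in $S_i$. Let $F_i$ be the indicator that all
clusters meeting $S_i$ have diameter at most $\eps/4$ and that
$|(h,f_i)|\le M$. It depends only on the $\eps/3$-neighbourhood of $S_i$. Put
$F=F_1F_2F_3F_4$. By Corollary~\ref{cor:rsw}(iii), \eqref{eq:shift} and
\eqref{eq:dom}, we have $\liminf\mu(F)>0$ once $M$ is large. Put $W=X(g)^2-v$.
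We claim that
\begin{equation}\label{eq:null}
 \mu(WF)\to0 .
\end{equation}

Call $(a_1,\dots,a_4)\in\C^4$ \emph{null} if $\mu(W\prod_iF_i^{a_i})\to0$,
where $F_i^{a_i}$ is the translate of $F_i$ by any lattice vectors converging to
$a_i$.

\emph{Step 1.} Suppose that a horizontal line separates all four translates
from the support of $g$. Summing over integer shifts,
$\mu(W\prod F_i^{a_i})=\E[WN]$. Here $N$ is a function of the gradient on the
far side of the line, and $0\le N\le2M+1$. Reflection positivity gives
$|\E[WN]|\le(2M+1)\,\E[W\,\vartheta W]^{1/2}$. By Lemma~\ref{lem:plane}, $X(g)$
and its reflection are asymptotically independent Gaussians of variance $v$,
with convergence of moments. So this configuration is null.

\emph{Step 2.} Let $e$ be one of the eight axis and diagonal directions.
Suppose that a line normal to $e$ strictly separates $F_i^{a_i}$ from the other
three factors and from the support of $g$, with $e$ pointing towards
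$F_i^{a_i}$. Suppose also that replacing $a_i$ by $a_i+se$ gives a null
configuration for all large $s$. Then $(a_1,\dots,a_4)$ is null.

Indeed, by \eqref{eq:shift} both $F_i^{a_i}$ and the product of the remaining
factors, including $W$, are bounded in $L^2(\mu)$. By \eqref{eq:spectral}, the
expectation extends as a function of $s$ to a holomorphic function on a
half-plane $\{\operatorname{Re}s>-s_0\}$, with $s_0>0$, bounded uniformly in
$\delta$. Every subsequential limit vanishes for large real $s$, and hence at
$s=0$.

\emph{Step 3.} We move the factors one at a time, each move being long compared
with the current configuration. After such a move in direction $e$, the factor
is also separated from the rest in the two directions at $45^\circ$ from $e$.
Move $F_2$ east and then north-east. Move $F_3$ west and then north-west. Move
$F_4$ south, south-east, east and north-east. The first move of each factor
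satisfies the separation hypothesis because of the gaps at the corners. At the
end all four factors lie above height $3/4$, so Step 1 applies. Using Step 2
for the moves in reverse order proves \eqref{eq:null}.

\emph{Step 4.} Take $Q_\delta$ so large that \eqref{eq:null} also holds for
$\mu_{Q_\delta}$. Explore from $\bigcup S_i$. This decides $F$, and the pinned
set obtained contains a square that does not depend on $\eps$. On $\{F=1\}$,
explore next from the four squares of half-side $2\eps$ at the corners of
$B(0,1)$. By Corollary~\ref{cor:rsw}(i), with conditional probability
$1-o_\eps(1)$ all the new clusters have diameter at most $1/4$. The explored set
then contains $\partial B(0,1)$ and misses the support of $g$. As fourth
moments are bounded,
\[
 \mu_{Q_\delta}\big(X(g)^2F\big)
 \le\mu_{Q_\delta}(F)\big(\Var_{B(0,1)^c}X(g)+o_\eps(1)\big).
\]
Combine this with \eqref{eq:null} and let $\eps\to0$.
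\end{proof}

\begin{theorem}\label{thm:dirichlet}
Let $K_\delta\to K$ be admissible. For every bounded continuous $f$,
\[
 \log\E_{K_\delta}e^{(h,f)}\to\frac\be2\,G_K(f,f).
\]
In particular, $h$ converges to the GFF in $K^c$, with convergence of moments.
\end{theorem}

\begin{proof}
For $g\in C_c^\infty(K^c)$, comparison with a free square bounds
$\limsup\log\E e^{X(g)}$ by $\frac\be2\int|\nabla g|^2$, and similarly for the
variance. Consider any subsequential limit of the quadratic form
$\be\int|\nabla g|^2-\Var X(g)$. It is positive semidefinite. By
Proposition~\ref{prop:lower}, scaling and Lemma~\ref{lem:group}(a), it vanishes
on functions supported in a sufficiently small square about any point of $K^c$.
A partition of unity shows that it vanishes identically. By
Lemma~\ref{lem:group}(b), $X(g)$ is asymptotically Gaussian.

Put $u_\delta=G^\delta_{K_\delta}f$. Then $(h,f)-X(g)=\cE(\hh,u_\delta-g)$, and
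by (G2)
\[
 \cE(u_\delta-g)=(f,u_\delta)-2(f,g)+\cE(g)\to\int|\nabla(G_Kf-g)|^2 .
\]
The right side is small for a suitable $g\in C_c^\infty(K^c)$. By
\eqref{eq:dom}, $(h,f)$ converges in law to the stated Gaussian. Its exponential
moments are bounded, so they converge too.
\end{proof}

\section*{Part II. Geometric analysis of the clusters}
\addcontentsline{toc}{section}{Part II. Geometric analysis of the clusters}

\section{The first passage inequality}

Let $K$ and $\Gamma$ be disjoint pinned sets with $K^c\subset B(0,R)$. Let
$Z(k)$ be the partition function with values $k$ on $K$ and $0$ on $\Gamma$.
Let $\hat\P$ be the law in which the common value $H\in\Z$ on $K$ is summed over
as well. Its increments are restricted to a subgroup of those of a free square.

\begin{lemma}\label{lem:H}
If $\Gamma$ has a component of diameter at least $a$, then
$\hat\P(H=0)\ge c$ and $Z(k)\le CZ(0)/k^2$. The constants depend only on
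$a$, $R$ and $\beta$.
\end{lemma}

\begin{proof}
Let $w$ be harmonic with values $1$ on $K$ and $0$ on $\Gamma$. Then
$\cE(w)\ge c$ and $H=\cE(\hh,w)/\cE(w)$. By \eqref{eq:dom}, $\hat\E H^2\le C$.
By Lemma~\ref{lem:group}(c), zero is a most likely value of $H$. Both claims
follow.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $K^c\subset B(0,R)$ and $a>0$. For small $\delta$, uniformly in $K$, the
$\P_K$-expected number of clusters of diameter at least $a$ is bounded. For
$k\ge1$, the expected number of components of $\{\hh>k\}$ of diameter at least
$a$ is at most $C/k^2$.
\end{lemma}

\begin{proof}
Reveal the clusters one at a time. By (M2) and Corollary~\ref{cor:rsw}(ii), each
time a large one is found there is conditional probability at least $c$ that
none remains. This proves the first claim. By (M3), the intensity of a positive
level-$k$ cluster $C$ is $Z(k)/Z(0)$ times that of the same set as a positive
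level-$0$ cluster, with $\Gamma=\bar C$. Apply Lemma~\ref{lem:H}.
\end{proof}

The next inequality is a one-sided lattice version of the description of first
passage sets by Brownian hitting times in \cite{ALS1}.

\begin{lemma}\label{lem:FP}
Let $K_\delta\to K$ be admissible, with boundary values $b\in\{0,k\}$, $k\ge1$.
Let $A_\delta$ be the union of $K_\delta$ and the closures of the clusters
touching it, and let $A$ be a subsequential limit in law. For bounded continuous
$f\ge0$ put $m=\limsup\E^b(h\one_{K_\delta^c},f)$ and
\[
 T=G_K(f,f)-G_A(f,f)=\int|\nabla\hat u|^2,\qquad\hat u=G_Kf-G_Af .
\]
Then $\E\,e^{-t^2\be T/2}\ge e^{-tm}$ for all $t>0$.
\end{lemma}

\begin{proof}
The field is positive on the clusters touching $K_\delta$, and given these the
rest has law $\P_{A_\delta}$. Write $Y=(h\one_{K_\delta^c},f)$. By
Lemma~\ref{lem:group}(b),
\[
 \exp\Big(-t\,\E^bY+\frac{t^2}2\Var_{K_\delta}(h,f)\Big)
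 \le\E^be^{-tY}\le\E\big[\E_{A_\delta}e^{-t(h,f)}\big].
\]
The sets $A_\delta$ are admissible. Apply Theorem~\ref{thm:dirichlet} on both
sides, with bounded convergence on the right.
\end{proof}

\begin{corollary}\label{cor:collar}
Let $K_\delta$ be admissible, $k\ge1$ and $a>0$. Under $\P^k_{K_\delta}$, with
probability bounded below, $A_\delta$ stays within distance $a$ of $K_\delta$.
\end{corollary}

\begin{proof}
Take $f=1$. If $A_\delta$ reaches distance $a$, then its limit contains a
continuum of diameter at least $a/2$ at distance at least $a/2$ from $K$. There
$\hat u=G_K1\ge ca^2$, so $T\ge c'>0$. Lemma~\ref{lem:FP} gives
$\P(T<c')\ge e^{-tm}-e^{-t^2\be c'/2}$, which is positive for large $t$.
\end{proof}

\begin{proposition}[No touching]\label{prop:notouch}
Let $K_\delta$ and $K_\delta\cup\Gamma_\delta$ be admissible, with
$\dist(K_\delta,\Gamma_\delta)\ge a$. Put the value $k\in2\Z_{>0}$ on $K_\delta$
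and $0$ on $\Gamma_\delta$. Then
\[
 \lim_{\eps\to0}\limsup_{\delta\to0}\
 \P\big(\text{a cluster touching $K_\delta$ comes within $\eps$ of
 $\Gamma_\delta$}\big)=0 .
\]
\end{proposition}

\begin{proof}
Pass to a subsequence along which $K_\delta\to K$ and $\Gamma_\delta\to\Gamma$,
and the union of $K_\delta$ and the clusters touching it converges in law to
$A'$. We must show that $A'\cap\Gamma=\emptyset$ almost surely. Put
$U=(K\cup\Gamma)^c$. Let $w$ be the continuous function that is harmonic in $U$
with values $1$ on $K$ and $0$ on $\Gamma$. Its energy $\cE(w)$ is finite.

\emph{Step 1: $\hat\P(H=k)\ge c$.} Start from zero values on both sets. By
Corollary~\ref{cor:collar}, applied to $k/2-\hh$, with probability at least $c$
no level-$k/2$ cluster touches both $K_\delta$ and $\Gamma_\delta$. On this
event reflect the level-$k/2$ clusters that touch $K_\delta$. By (M1) this gives
$Z(k)\ge cZ(0)$. Now use Lemma~\ref{lem:H}.

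\emph{Step 2: $\E(h,f)\to k\,(w,f)$ for $f\in C_c^\infty(U)$.} Under $\hat\P$,
\[
 (h,f)=H\,(w_\delta,f)+Y,\qquad
 Y=\cE(\hh,G^\delta_{K_\delta\cup\Gamma_\delta}f).
\]
Approximate $Y$ by $X(g)$ as in Theorem~\ref{thm:dirichlet}, and compare with a
free square. This gives $\limsup\hat\E Y^2\le\be G_{K\cup\Gamma}(f,f)$. By
Lemma~\ref{lem:group}(b) and Theorem~\ref{thm:dirichlet}, the conditional
variance of $Y$ given $H$ is at least $\be G_{K\cup\Gamma}(f,f)-o(1)$. Hence
$\hat\E[Y\mid H]\to0$ in $L^2$. By Step 1, $\hat\E[Y\mid H=k]\to0$.

\emph{Step 3: a family of test functions.} For $\sigma\in(0,1/2)$ let $\phi$ be
smooth and concave on $[0,1]$, linear near $0$, with $\phi(0)=0$ and
$\phi(s)=1-s$ for $s\ge\sigma$. Put $f=-\phi''(w)|\nabla w|^2$. Then $f\ge0$ has
compact support in $U$, and $G_{K\cup\Gamma}f=\phi(w)$. The flux of $w$ through
each of its level lines is $\cE(w)$. So the coarea formula gives
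\[
 (w,f)=-\cE(w)\int_0^1s\,\phi''(s)\,ds=\cE(w).
\]
Lemma~\ref{lem:FP} applies with $A=A'\cup\Gamma$ and $m=k\,\cE(w)$. Taking
$t=L^{-1/2}$ yields
\begin{equation}\label{eq:levy}
 \P(T\ge L)\le CL^{-1/2},\qquad\text{uniformly in }\sigma .
\end{equation}
Here $T$ is the energy of a continuous function $\hat u$ that equals $\phi(w)$
on $A'\cup\Gamma$.

\emph{Step 4: touching costs infinite energy.} Choose $r_0$ much smaller than
$a$ and than the components of $\Gamma$, such that $w\le1/2$ within distance
$2r_0$ of $\Gamma$. Let $\eta<r_0$. If $A'$ meets $\Gamma$, then it contains a
continuum $A''$ that joins $K$ to a point $y$ with $\dist(y,\Gamma)=\eta$ and
stays at distance at least $\eta$ from $\Gamma$. The function $w$ is positive
on the components of $\Gamma^c$ that meet $K$. So there is a deterministic
$\sigma=\sigma(\eta)>0$ with $w\ge\sigma$ on $A''$, and we use this $\sigma$ in
Step 3.

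Every circle about $y$ with radius in $(\eta,r_0)$ meets $\Gamma$, where
$\hat u=0$. It also meets $A''$, where $\hat u=1-w\ge1/2$. Therefore
\[
 T\ge\int_\eta^{r_0}\frac{dr}{8\pi r}.
\]
By \eqref{eq:levy}, $\P(A'\cap\Gamma\ne\emptyset)\le C(\log(r_0/\eta))^{-1/2}$.
Let $\eta\to0$.
\end{proof}

\section{Local connectivity}

\begin{proposition}\label{prop:ULC}
Let $K_\delta$ be admissible, connected and ULC. Let $\hh$ have law
$\P^j_{K_\delta}$ for an integer $j\ge0$, and put
$\mathcal Z=K_\delta\cup\{\hh\ne0\}$. For all $a,\eta>0$ there is $\eps>0$ such
that the following holds for small $\delta$ with probability at least $1-\eta$.
Any two points within distance $\eps$, each lying in a component of
$\mathcal Z$ of diameter at least $a$, are joined in $\mathcal Z$ by a path of
diameter at most $a$.
\end{proposition}

\begin{proof}
Choose $r<a/20$ so that points of $K_\delta$ within distance $4r$ are joined in
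$K_\delta$ by paths of diameter at most $a/2$. By a finite covering, it suffices
to treat pairs of points in one square $B(x,r/4)$, with an arbitrarily small
failure probability $3\eta'$. Put $B=B(x,r)$.

By Lemma~\ref{lem:barrier}, applied to $\pm(\hh-j)$, there is an even $k>j$ such
that with probability $1-\eta'$ all components of $\{|\hh|>k\}$ have diameter
less than $r/4$. Reveal $\hh$ outside the interior of $B$, and on the components
of $\{|\hh|>k\}$ that meet $\partial B$. Call the resulting pinned set $K'$. Its
boundary values lie in $[-k,k]$. We work on the event that $K'$ misses
$B(x,3r/4)$.

A \emph{local cluster} is a component of $\{\hh\ne0\}\setminus(K'\cup K_\delta)$.
First reveal those that touch $K_\delta$, and let $A_0$ be their closure together
with $K_\delta$. Then reveal, one at a time, the other local clusters that touch
$K'$. Let $A_i$ be $A_0$ together with everything revealed up to the $i$-th of
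these that meets $B(x,r/2)$.

Given $A_i$, the boundary values are zero on $A_i$ and at most $k$ in absolute
value on $K'$. Let $\Gamma\subset A_i$ be any pinned set disjoint from $K'$. By
Lemma~\ref{lem:abs}, the unrevealed local clusters touching $K'$ are dominated by
the clusters touching $K'$ under the law with values $k$ on $K'$, $0$ on
$\Gamma$, and no other pins. We use this twice.

Take first $\Gamma=\emptyset$. By Corollary~\ref{cor:collar}, with conditional
probability at least $c$ no further local cluster touching $K'$ meets
$B(x,r/2)$. Hence, with probability $1-\eta'$, the process stops after at most
$N$ steps, where $N$ does not depend on $\delta$.

Next let $\Gamma$ be the union of the components of $A_i\cap B(x,r/2)$ that meet
$B(x,r/4)$. Each reaches $\partial B(x,r/2)$, since every point of $A_i$ is
connected in $A_i$ to $K'$ or to infinity. So Proposition~\ref{prop:notouch}
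applies, uniformly in $K'$ and $\Gamma$. For small $\eps$, with probability
$1-\eta'$, for every $i\le N$ no unrevealed local cluster touching $K'$ comes
within $\eps$ of $A_i\cap B(x,r/4)$.

On these events, take two points of $B(x,r/4)$ as in the statement. Each lies in
$A_0$ or in a local cluster touching $K'$, because its component in $\mathcal Z$
is too large to fit in $B$. As they are within $\eps$, either they lie in the
same local cluster or both lie in $A_0$. In the first case they are joined inside
$B$. In the second case each is joined inside $B$ to $K_\delta$, and the two
endpoints are joined in $K_\delta$ by a path of diameter at most $a/2$.
\end{proof}

The proposition says that the moduli of local connectivity of the large
components of $\mathcal Z$ are tight, and that distinct large components stay
apart. In the sequel we pass to subsequences and use the Skorokhod
representation, including these moduli among the converging variables. Random
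sets are then almost surely convergent and ULC.

\begin{lemma}\label{lem:holes}
Let $A_\delta$ be connected and ULC, and let it converge to a set $A$ with more
than one point. Then the collection of boundary loops of the holes of $A_\delta$
converges to that of $A$.
\end{lemma}

\begin{proof}
The complement of a hole is ULC with a comparable modulus. To join two nearby
points of it, follow the segment between them, and replace the part between its
first and last visits to $A_\delta$ by a path in $A_\delta$.

Let $z$ lie in a hole $O$ of $A$. The hole $O_\delta\ni z$ converges to $O$ in the
sense of Carath\'eodory. By \cite[Corollary 2.4]{Pom}, the Riemann maps converge
uniformly on the closed disc. So $\partial O_\delta\to\partial O$ as loops, and
distinct holes of $A$ come from distinct holes of $A_\delta$.

It remains to see that every large hole arises in this way. Let $a$ and $\eps$
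be as in the definition of ULC for $O_\delta^c$, with $\eps<a$. Suppose that
$O_\delta$ has diameter larger than $12a$ but contains no disc of radius
$\eps/10$. Take a circle of radius $4a$ about a point of $O_\delta$. Choose points
of $O_\delta^c$ near this circle, at spacing less than $\eps$, and join
consecutive ones in $O_\delta^c$. This gives a closed path that disconnects
$O_\delta$, a contradiction. So a large hole contains a disc of fixed size, and
along a subsequence it contains a fixed point outside $A$.
\end{proof}

\section{Identification of the limit}

In this section $K_\delta\to K$ is admissible, connected and ULC. By
Theorem~\ref{thm:dirichlet}, under $\P^j_{K_\delta}$ the field $h-j$ converges to
a GFF $\Phi$ in $K^c$. The holes of $K$ are simply connected.

\subsection{First passage sets}

\begin{proposition}\label{prop:FPS}
Let $j\ge1$. Under $\P^j_{K_\delta}$, let $A_\delta$ be the union of $K_\delta$
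and the closures of the clusters touching it. Then $A_\delta$ is ULC. Jointly
with the field, it converges to the union of $K$ and the sets $\A_{-j}$ in the
holes of $K$. The boundary loops of its holes converge as well.
\end{proposition}

\begin{proof}
Off $K_\delta$ write $h=\nu_\delta+h'$, where $\nu_\delta=h\one_{A_\delta}\ge0$.
Given $(A_\delta,\nu_\delta)$, the field $h'$ has law $\P_{A_\delta}$. The
expected total mass of $\nu_\delta$ is bounded, since $\E h=j$. In a
subsequential limit, $\Phi+j=\nu+\Phi'$, where $\nu$ is a positive measure
carried by $A$. By Theorem~\ref{thm:dirichlet}, given $(A,\nu)$ the field
$\Phi'$ is a GFF in $A^c$. In each hole of $K$, (C1) identifies $A$ with
$\A_{-j}$. The other claims are Proposition~\ref{prop:ULC} and
Lemma~\ref{lem:holes}.
\end{proof}

\subsection{Excursion clusters}

To apply (C3) we must know that the limiting clusters carry mass everywhere.

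\begin{lemma}\label{lem:ghost}
Let $A$ be a local set of a GFF in $O$, and let $V$ be an open disc with
$\bar V\subset O$. Almost surely, if $\Phi_A$ vanishes on $V$, then $A\cap V$
contains no continuum with more than one point.
\end{lemma}

\begin{proof}
Let $W_n$ be increasing finite-dimensional spaces of test functions in $V$, whose
union contains the bumps on all rational squares in $V$. The restriction of
$\Phi$ to $W_n$ is a centred Gaussian vector with a nonsingular covariance
$\Sigma$. On $E=\{\Phi_A|_V=0\}$ its conditional law is centred Gaussian with a
covariance $\Sigma_A\le\Sigma$. Comparing the densities at the origin gives
\[
 \E\big[\one_E\,(\det\Sigma/\det\Sigma_A)^{1/2}\big]\le1 .
\]
For $f\in W_n$, the ratio of determinants is at least the ratio of the variances
of $(\Phi,f)$ under $\Sigma$ and $\Sigma_A$. For bumps shrinking to a point of a
continuum in $A\cap V$, the first variance diverges, and the second is bounded by
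(G1). Let $n\to\infty$ and use Fatou's lemma.
\end{proof}

\begin{proposition}\label{prop:exc}
Under $\P_{K_\delta}$ the clusters, with their signs and boundary loops, converge
jointly with the field to the excursion clusters of $\Phi$ in the holes of $K$.
\end{proposition}

\begin{proof}
Give each cluster $C$ the measure $\nu_C=|h|\one_C$. By Lemma~\ref{lem:barrier}
the number of clusters above any given diameter is tight, and by \eqref{eq:ES} so
are their masses. Cover the domain by squares $S$ of side $\eps$, and let $3S$ be
the concentric square of three times the size. By \eqref{eq:ES} and
\eqref{eq:dom},
\begin{equation}\label{eq:small}
 \E\sum_{\diam C\le\eps}(\nu_C,1)^2\le\sum_S\Var(h,\one_{3S})
 \le C\eps^2\log(1/\eps).
\end{equation}

Take a subsequential limit $(\Phi,(C_i,\nu_i,s_i)_i)$. The $C_i$ form a locally
finite family of nondegenerate continua. By Proposition~\ref{prop:ULC} with
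$j=0$, they are disjoint from each other and from $K$. This is (C3)(iii). The
signs are independent and uniform given the rest, and \eqref{eq:small} gives
$\Phi=\sum s_i\nu_i$ in $L^2$. Every subsum, chosen and ordered without looking at
the signs, is a martingale in $H^{-1-\eps}$ whose second moments are bounded by
that of $\Phi$. It therefore converges almost surely. This gives (C3)(i).

Let $O$ be a hole of $K$, and let $\gamma$ be a path in $\bar O$ that starts on
$\partial O$. Explore from its closed $\eps$-neighbourhood $\gamma_\eps$. Outside
a countable set of values of $\eps$, almost surely no $C_i$ is at distance exactly
$\eps$ from $\gamma$. The explored set then converges to
\[
 A^\eps=K\cup\gamma_\eps\cup\bigcup_{C_i\cap\gamma_\eps\ne\emptyset}C_i .
\]
By (M2), \eqref{eq:small} and Theorem~\ref{thm:dirichlet}, given these clusters
with their measures and signs, the sum over the other clusters is a GFF off
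$A^\eps$. Let $\eps\downarrow0$. We find that
$A=K\cup\gamma\cup\gamma^{\rm exc}$ is local, with
\[
 \Phi_A=\sum_{C_i\cap\gamma\ne\emptyset}s_i\nu_i .
\]
This distribution vanishes off $\gamma^{\rm exc}$. By Lemma~\ref{lem:ghost},
$\gamma\cap O\subset\gamma^{\rm exc}$. This proves (C3)(ii).

Finally let $x\in C_i\subset O$. Some line with rational coefficients meets $C_i$
and avoids $x$. So one of countably many chords $\gamma$ of $O$ meets $C_i$ and
avoids $x$. Every sufficiently small disc $V\ni x$ misses all other clusters that
meet $\gamma$, by disjointness and local finiteness. On $V$ we then have
$\Phi_A=s_i\nu_i$, and Lemma~\ref{lem:ghost} gives $\nu_i(V)>0$. Thus $\nu_i$ has
support $C_i$.

By (C3), the limit is the excursion decomposition in each hole of $K$. The
boundary loops converge by Proposition~\ref{prop:ULC} and
Lemma~\ref{lem:holes}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:clusters} and \ref{thm:main}}

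\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
For $k=0$, apply Proposition~\ref{prop:exc} with $K_\delta=D_\delta^c$. For
$k\ne0$, apply Proposition~\ref{prop:FPS} to $\hh-k$ or to $k-\hh$. The level-$k$
cluster $A_{k,\delta}$ containing $D_\delta^c$ is ULC and converges to
$\A_k\cup D^c$. Condition on it and apply Proposition~\ref{prop:exc} to $\hh-k$,
with $K_\delta=A_{k,\delta}$. All limits are functions of $\Phi$, so the
convergence holds jointly in $k$.

The limiting clusters are disjoint and their holes converge, so the property of
being outermost passes to the limit. By the construction in (C3), the outer
boundaries of the outermost clusters form a $\CLE_4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Going clockwise round a face, $\hh$ increases by one at each incoming arrow and
decreases by one at each outgoing arrow. So the left-turn rule joins the two ends
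of each maximal arc of the boundary of the face on which $\hh>k$, for each $k$.
The loops of $\fL_\delta$ therefore follow the boundary loops of the holes of the
positive level-$k$ clusters, within distance $O(\delta)$ and with the cluster on
their left. This correspondence is a bijection, except for holes consisting of a
single face.

Theorem~\ref{thm:clusters} gives convergence of the loops at any finite set of
levels. Every loop at a level $k$ with $|k|\ge k_0$ lies, up to $O(\delta)$, in a
hole of $A_{k_0,\delta}$ or $A_{-k_0,\delta}$. These holes converge to those of
$\A_{\pm k_0}$. If $2\lambda n\le k_0$, then by (C1) and (C2) the latter lie inside
nested $\CLE_4$ loops of generation at least $n$. Their maximal diameter thus
tends to zero as $k_0\to\infty$.
\end{proof}

\section{The critical point}

Let $\beta=\beta_c$, so that $2\lambda=1$ by Theorem A. The last sentence of
Theorem~\ref{thm:critical} now follows from (C2) and the construction in (C3).
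Each nested loop that separates the labels $k$ and $k+1$ bounds exactly one hole
of exactly one positive level-$k$ cluster, and there are no other boundary loops.
We prove the convergence.

\subsection{Iterated first passage sets}

For a word $w$ in the letters $+$ and $-$, let $s(w)$ be the number of plus signs
minus the number of minus signs. Put $A^\emptyset=D_\delta^c$. Let $A^{w\pm}$ be
$A^w$ together with the closures of the components of
$\{\hh\ne s(w)\pm1\}\setminus A^w$ that touch it. Off $A^w$ the field has law
$\P^{s(w)}_{A^w}$. Moreover,
\begin{equation}\label{eq:new}
 h\le s(w)\ \text{ on the vertices of }A^{w+}\setminus A^w,\qquad
 h\ge s(w)\ \text{ on those of }A^{w-}\setminus A^w .
\end{equation}

By Proposition~\ref{prop:FPS} and induction, we may assume that almost surely
every $A^w$ is ULC and converges, with its holes, to an iterated first passage set
$\A^w$. By (C2) these sets have the following properties.
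\begin{itemize}
\item The holes of $\A^{w\pm}$ are the insides of nested $\CLE_4$ loops with label
$s(w)\pm1$ and parent label $s(w)$. Every nested loop arises in this way.
\item The closure of a hole of $\A^{w\pm}$ is disjoint from $\A^w$.
\item The maximal diameter of the holes of $\A^w$, over all words of length $n$,
tends to zero as $n\to\infty$.
\end{itemize}

Call two vertices \emph{$*$-adjacent} if they lie on a common face. Since $A^w$ is
connected, a $*$-connected set of vertices outside $A^w$ lies in a single hole.

Each loop $\gamma$ of a non-crossing decomposition separates two consecutive
levels $k-1$ and $k$. By symmetry we treat only loops whose higher side is the
inside, and we say that they have \emph{type $k$}. The inner endpoints of the edges
crossed by $\gamma$ form a closed $*$-path $I$ on which $h\ge k$. The outer
endpoints form a closed $*$-path $J$ on which $h\le k-1$. Each edge is crossed at
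most once at a given level. Moving the crossing points along the edges changes
loops by $O(\delta)$ only, and we do so freely.

Say that $\gamma$ is \emph{attached} to a hole $O_\delta$ of $A^{w+}$, where
$s(w)=k-1$, if $I\subset O_\delta$ and $J$ meets $A^{w+}$.

\begin{lemma}\label{lem:attached}
For each $\eps>0$ there is $n$ such that, for small $\delta$, every loop of type
$k$ and diameter at least $\eps$ is attached to a hole of some $A^{w+}$, where $w$
has length less than $n$.
\end{lemma}

\begin{proof}
We build the word letter by letter. If $I$ lies in a hole of $A^w$ and $s(w)<k$,
append $+$. By \eqref{eq:new}, $I$ lies in a hole of $A^{w+}$. If $J$ lies in a hole
of $A^w$ and $s(w)\ge k$, append $-$. Then $J$ lies in a hole of $A^{w-}$. So does
$I$, because holes are simply connected.

One of the two rules applies to the empty word, since $h=0$ on $A^\emptyset$. The
procedure stops only when a plus sign has brought $s$ to $k$ and $J$ meets the new
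set, that is, when $\gamma$ is attached. At every stage $I$ lies in a hole, which
therefore has diameter at least $\eps/2$. This bounds the length of the word.
\end{proof}

\subsection{The loop along a hole}

\begin{lemma}\label{lem:squeeze}
Let $s(w)=k-1$, and let the holes $O_\delta$ of $A^{w+}$ converge to a hole $O$ of
$\A^{w+}$.
\begin{itemize}
\item[(a)] Loops attached to $O_\delta$ whose diameters are bounded below converge
to $\partial O$.
\item[(b)] For small $\delta$, some loop attached to $O_\delta$ surrounds any given
point of $O$.
\item[(c)] If two sequences of loops of type $k$ converge to $\partial O$, they
eventually coincide.
\end{itemize}
\end{lemma}

\begin{proof}
Call a vertex \emph{low} if $h\le k-1$. The set $\bar O$ is disjoint from $\A^w$. So
by \eqref{eq:new} all vertices of $A^{w+}$ near $\bar O$ are low. The holes of
$A^{w+-}$ converge to holes whose closures avoid $\partial O$. Hence those that come
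within $2\delta$ of $\partial O_\delta$ have diameter at most some
$\eps_\delta\to0$. By \eqref{eq:new}, low vertices of $O_\delta$ are outside
$A^{w+-}$. We conclude:
\begin{itemize}
\item[($*$)] a $*$-connected set of low vertices of $O_\delta$ that comes within
$2\delta$ of $\partial O_\delta$ has diameter at most $\eps_\delta$.
\end{itemize}

(a) Draw $\gamma$ inside $O_\delta$, by crossing each edge close to its endpoint in
$I$. For each crossed edge whose outer endpoint lies in $A^{w+}$, the part of the
edge from $\gamma$ to $\partial O_\delta$ is a \emph{spoke}. The spokes lie outside
$\gamma$, do not cross each other, and have length at most $\delta$. By ($*$), the
arc of $\gamma$ between consecutive spokes has diameter at most
$\eps_\delta+4\delta$.

Let $\varphi_\delta$ be the Riemann map onto $O_\delta$. It converges uniformly to a
homeomorphism from the closed disc onto $\bar O$. The ends of the spokes correspond
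to points $\xi_1,\dots,\xi_m$ of the unit circle. By planarity they occur in the
same cyclic order as the spokes along $\gamma$. Consecutive $\xi_i$ are close to each
other, because their images are.

The arcs $[\xi_i,\xi_{i+1}]$ tile the circle, and each is either short or almost the
whole circle. In the second case all the $\xi_i$ are close together, and $\gamma$ is
small. So all the arcs are short. Matching them with the arcs of $\gamma$ shows that
$\gamma$ is uniformly close to the loop $\partial O_\delta$.

(b) Draw the loops at this level so that, near $\bar O$, they cross each edge close
to its higher endpoint. They then avoid $\partial O_\delta$. Let $W$ be the component
of their complement that contains $\partial O_\delta$. Every vertex of
$W\cap O_\delta$ is joined to $\partial O_\delta$ by a low $*$-path. By ($*$), it lies
within $\eps_\delta+2\delta$ of $\partial O_\delta$.

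So a given point of $O$ is not in $W$, and it is surrounded by a loop
$\gamma\subset O_\delta$ that bounds $W$. This loop has type $k$, its diameter is
bounded below, and $I\subset O_\delta$. If $J$ avoided $A^{w+}$, then $J$ and a low
$*$-path from $J$ to $\partial O_\delta$ would contradict ($*$). Thus $\gamma$ is
attached.

(c) Let $\gamma$ have type $k$ and be close to $\partial O$ as a loop. Its path $I$
avoids $A^{w+}$, whose nearby vertices are low, and it surrounds a fixed point of
$O$. So $I\subset O_\delta$. If $J$ avoided $A^{w+}$, it would lie in a hole of
$A^{w+-}$ inside $O_\delta$, and the closure of the limit of this hole would contain
$\partial O$. This is impossible, so $\gamma$ is attached.

Two distinct such loops would be nested. A spoke of the inner one would have to
cross the outer one. But its edge is crossed only once at this level.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
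By Lemmas~\ref{lem:attached} and \ref{lem:squeeze}(a), every large lattice loop is
close to a nested $\CLE_4$ loop that separates the same two levels, with the higher
one on the same side. By parts (a) and (b), every nested loop is approximated in this
way. By part (c), the approximating loop is unique. Only finitely many nested loops
exceed a given diameter, so this is the required matching. The argument is
deterministic once the sets $A^w$ converge, and so it applies to every decomposition.

A loop is oriented counterclockwise exactly when its label exceeds that of its
parent. By (C2), the orientations are independent and uniform.
\end{proof}

\end{document}
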